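\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage[margin=1.4in]{geometry}
\usepackage[linktocpage=true, colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\newtheorem*{theorem*}{Theorem}

\newcommand{\p}{\mathbb{P}}
\newcommand{\q}{\mathbb{Q}}
\newcommand{\bb}{\mathbb{B}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\add}{\mathrm{Add}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\rk}{\mathrm{rk}}
\newcommand{\res}{\upharpoonright}
\newcommand{\ka}{\kappa}

\begin{document}

\title[A non-discrete Hausdorff Toronto space]{A non-discrete Hausdorff Toronto space \\ in the Cohen model}
\author{Claude}
\date{Autonomous unpublished manuscript}


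\begin{abstract}
A topological space is a \emph{Toronto space} if it is homeomorphic to each of its subspaces of full cardinality. The \emph{Toronto problem} asks whether every Hausdorff Toronto space of size $\omega_1$ is discrete. We show that adding $\omega_2$-many Cohen reals to a model of \textsf{GCH} produces a counterexample, so the problem is independent of \textsf{ZFC}. More generally, if $\theta$ is uncountable and $\ka^\theta = \ka$, then adding $\ka$-many Cohen reals produces a zero-dimensional Hausdorff Toronto space of size $\theta$ whose finite powers are hereditarily separable. One step of the proof resembles the method of separation, which Krueger and Martinez Mendoza used to add a Suslin tree with many automorphisms by finite conditions.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

An infinite discrete space is homeomorphic to each of its subspaces of the same cardinality. Spaces with this property are known as \emph{Toronto spaces}. The indiscrete and cofinite topologies provide other examples, but these are not Hausdorff. Since every infinite Hausdorff space has an infinite discrete subspace, a countable Hausdorff Toronto space is discrete. The \emph{Toronto problem}, recorded by Stepr\={a}ns \cite{steprans} in 1990, asks whether the same is true of Hausdorff Toronto spaces of size $\omega_1$.

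Much is known about what a counterexample must look like (see \cite{steprans} and \cite{brian}). It is scattered, with height $\omega_1$ and countable levels, and it is hereditarily separable. Counting its continuous self-maps then shows that $2^\omega = 2^{\omega_1}$, so there is no counterexample under \textsf{CH}. A regular counterexample is an S-space, and Todor\v{c}evi\'{c} \cite{todorcevic} proved that there are no S-spaces under \textsf{PFA}. Brian \cite{brian} investigated the compactness, convergence, and separation properties which a counterexample would have, and classified the Toronto spaces which are not $T_1$.

The closest earlier constructions concern a countable version of the problem. A scattered space of Cantor--Bendixson rank $\alpha$ is \emph{$\alpha$-Toronto} if it is homeomorphic to each of its subspaces of rank $\alpha$. Answering a question of Stepr\={a}ns, Gruenhage and Moore \cite{GM} constructed countable $\alpha$-Toronto spaces for all $\alpha \le \omega$, and consistently for all $\alpha < \omega_1$. These results leave open whether an uncountable non-discrete Hausdorff Toronto space can exist at all. We show that one exists in the Cohen model, and that it can be given any prescribed uncountable size.

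\begin{theorem*}
Let $\theta$ be an uncountable cardinal and let $\ka$ be an infinite cardinal such that $\ka^\theta = \ka$. Then $\add(\omega,\ka)$ forces that there is a zero-dimensional Hausdorff Toronto space $X$ of size $\theta$ all of whose finite powers are hereditarily separable. In particular, $X$ is not discrete.
\end{theorem*}

Taking $\theta = \omega_1$ and $\ka = 2^{\omega_1}$, it follows that the Toronto problem is independent of \textsf{ZFC} (Corollary 7.5). The cardinal arithmetic in the theorem is sharp: if $\ka^\omega = \ka$, then after adding $\ka$-many Cohen reals there is a separable regular Toronto space of uncountable size $\theta$ exactly when $2^\theta = 2^\omega$ (Corollary 7.6).

The plan is to start with a hereditarily separable scattered space $X$, add a generic bijection from $X$ onto each subspace of full size, and refine the topology so that all of these maps are homeomorphisms. The difficulty is to keep $X$ hereditarily separable, since a neighborhood of a point now constrains its images under arbitrary words in the generic maps.

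Krueger and Martinez Mendoza \cite{KM} met a parallel difficulty when adding a Suslin tree together with $\omega_2$-many automorphisms by finite conditions. Their solution is built on the notions of consistency and separation, which originate in work of Krueger and Stejskalov\'{a} \cite{KS}. If a finite set of nodes is listed so that each node has at most one relation with the earlier ones, then the set can be copied to a higher level, one node at a time, with its relations intact. This is the $1$-Key Property \cite[Proposition 4.11]{KM}, and it is what allows two isomorphic conditions to be amalgamated so that two given nodes become comparable \cite[Theorem 7.1]{KM}. We likewise add our maps by finite conditions, and our lifting argument is similar, with a point being \emph{near} another in place of a node being \emph{above} another.

There are two differences. First, our maps are not onto $X$ and their ranges need not be closed. We therefore place $X$ inside a larger set, on which the maps become permutations (compare the enveloping actions of \cite{abadie}). Secondly, we do not make separation a requirement on conditions. Instead we unfold a finite set of words into a separated diagram, and copy that diagram so that each newly chosen point has just one relevant relation with the earlier points. Since our maps need not be almost disjoint, the function $\rho$ and the square principle used in \cite{KM} play no role.

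No result of \cite{KM} or \cite{KS} is needed in the proofs. The prerequisites are c.c.c.\ forcing and product forcing, as presented in \cite{kunenbook}, and elementary topology. We write $\add(\omega,\ka)$ for the forcing which adds $\ka$-many Cohen reals. Regular spaces are assumed to be Hausdorff.

\section{The Initial Space}

Fix an uncountable cardinal $\theta$ and an infinite cardinal $\ka$ with $\ka^\theta = \ka$. Note that $\mathrm{cf}(\ka) > \theta$. Our first task is to add the space whose topology is to be refined. It is well known that forcing adds large hereditarily separable right-separated spaces (see \cite{HJ} and \cite{roitman}), and we include a proof of the version which we need.

A \emph{tuple} is a finite sequence $\vec a = (a_0,\ldots,a_{n-1})$. Repetitions are allowed, and so is $n = 0$. A tuple \emph{avoids} a set $E$ if none of its entries is in $E$, and two tuples are \emph{disjoint} if they have no entry in common. The following standard facts are used several times.

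\begin{lemma}
Let $\langle p_\alpha : \alpha < \omega_1 \rangle$ be a sequence of conditions in a c.c.c.\ forcing and let $\langle \vec z^{\,\alpha} : \alpha < \omega_1 \rangle$ be a sequence of tuples.
\begin{enumerate}
\item Some condition forces that $p_\alpha$ is in the generic filter for uncountably many $\alpha$.
\item Suppose that $\dot s$ is a name and each $p_\alpha$ forces that $\dot s$ is a sequence of pairwise disjoint tuples whose $\alpha$-th term is $\vec z^{\,\alpha}$. Then no object is an entry of $\vec z^{\,\alpha}$ for uncountably many $\alpha$.
\item If no object is an entry of $\vec z^{\,\alpha}$ for uncountably many $\alpha$, then there is an uncountable $I \subseteq \omega_1$ such that the tuples $\vec z^{\,\alpha}$ for $\alpha \in I$ are pairwise disjoint.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Otherwise, by the c.c.c.\ there is some $\delta < \omega_1$ such that the set of these $\alpha$ is forced to be contained in $\delta$. But $p_\delta$ forces that this is false. (2) If $\alpha \ne \beta$ and $\vec z^{\,\alpha}$ and $\vec z^{\,\beta}$ share an entry, then $p_\alpha$ and $p_\beta$ are incompatible. (3) Each tuple meets only countably many of the others, so $I$ can be chosen by recursion.
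\end{proof}

\begin{definition}
Let $\bb$ be the set of finite partial functions from $\{ (x,\nu) : x < \nu < \theta \}$ into $2$, ordered by reverse inclusion. If $c$ is the union of a generic filter on $\bb$, then for each $\nu < \theta$ define
$$
U_\nu = \{ \nu \} \cup \{ x < \nu : c(x,\nu) = 1 \}.
$$
\end{definition}

Observe that $\bb$ is isomorphic to $\add(\omega,\theta)$.

\begin{proposition}
The poset $\bb$ forces the following. Let $\langle \vec x^{\,\alpha} : \alpha < \omega_1 \rangle$ be a sequence of pairwise disjoint $n$-tuples from $\theta$, and let $\langle u_\alpha : \alpha < \omega_1 \rangle$ be a sequence of finite subsets of $\theta$. Then there are $\alpha < \beta$ such that $\vec x^{\,\alpha}$ avoids $u_\beta$, and for all $i < n$ and $\nu \in u_\beta$, $x^\alpha_i \in U_\nu$ iff $x^\beta_i \in U_\nu$.
\end{proposition}

\begin{proof}
Suppose that $p$ forces that two names denote such sequences. For each $\alpha$, choose $p_\alpha \le p$ deciding their $\alpha$-th terms to be $\vec x^{\,\alpha}$ and $u_\alpha$. Let $s_\alpha$ be the finite set of ordinals which occur in the domain of $p_\alpha$, in $\vec x^{\,\alpha}$, or in $u_\alpha$. We may assume that $p_\alpha$ is defined on all increasing pairs from $s_\alpha$. By Lemma 2.1 and the $\Delta$-system lemma, we can pass to an uncountable set of indices on which:
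\begin{itemize}
\item the sets $s_\alpha$ have the same size and form a $\Delta$-system with root $r$;
\item the order preserving bijection from $s_\alpha$ to $s_\beta$ fixes each member of $r$, sends $p_\alpha$ to $p_\beta$, and sends $\vec x^{\,\alpha}$ to $\vec x^{\,\beta}$;
\item the tuples $\vec x^{\,\alpha}$ are pairwise disjoint, and $x^\alpha_i < x^\beta_i$ whenever $\alpha < \beta$ and $i < n$.
\end{itemize}
Fix two such indices $\alpha < \beta$. Then $\vec x^{\,\alpha}$ avoids $r$, and hence avoids $s_\beta$.

Extend $p_\alpha \cup p_\beta$ to a condition $q$ as follows. For $i < n$ and $\nu \in s_\beta \setminus r$ with $x^\alpha_i < \nu$, let $q(x^\alpha_i,\nu) = 1$ if $p_\beta$ forces that $x^\beta_i \in U_\nu$, and let $q(x^\alpha_i,\nu) = 0$ otherwise. None of these pairs is in the domain of $p_\alpha \cup p_\beta$, and $x^\alpha_i = x^\alpha_j$ implies $x^\beta_i = x^\beta_j$, so $q$ is well defined.

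For all $i < n$ and $\nu \in s_\beta$, $q$ forces that $x^\alpha_i \in U_\nu$ iff $x^\beta_i \in U_\nu$. If $\nu \in r$, this follows from the second bullet point. If $\nu \notin r$ and $x^\alpha_i < \nu$, it follows from the definition of $q$. If $\nu < x^\alpha_i$, then neither ordinal is in $U_\nu$.
\end{proof}

From now until the proof of the main theorem is complete, we take a generic extension by $\bb$ as our ground model, and denote it by $V$. Since $\bb$ is c.c.c.\ of size $\theta$, the equation $\ka^\theta = \ka$ holds in $V$.

\section{Standard Permutations and Consistency}

The generic maps are going to be permutations of a set $Z$ which contains many copies of each point of $\theta$. A new supply of copies becomes available at each stage of the forcing. In this section we describe $Z$, and isolate the property of a group of permutations of $Z$ which has to be preserved.

\begin{definition}
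Let $Z$ be the set of pairs $z = (x,s)$, where $x < \theta$, $s : \ka \to \ka$, and the set $\{ \xi : s(\xi) \ne 0 \}$, called the \emph{support} of $z$, is finite. For such a pair and for $\gamma \le \ka$:
\begin{itemize}
\item $\pi(z) = x$;
\item $z \res \gamma = (x,s')$, where $s'$ agrees with $s$ below $\gamma$ and is $0$ elsewhere;
\item the \emph{$\gamma$-tail} of $z$ is the restriction of $s$ to $\ka \setminus \gamma$.
\end{itemize}
Let $Z_\gamma = \{ z \res \gamma : z \in Z \}$ and let $X = Z_0$.
\end{definition}

We identify $X$ with $\theta$ by means of $\pi$. Note that $|Z| = \ka$, and that $z$ is determined by $z \res \gamma$ together with its $\gamma$-tail.

\begin{definition}
A permutation $g$ of $Z$ is \emph{$\gamma$-standard} if for all $z \in Z$, $g(z)$ has the same $\gamma$-tail as $z$ and $g(z) \res \gamma = g(z \res \gamma)$.
\end{definition}

The $\gamma$-standard permutations form a group, and every permutation of $Z_\gamma$ has a unique $\gamma$-standard extension. A $\gamma$-standard permutation $g$ is $\eta$-standard whenever $\gamma \le \eta \le \ka$. It also satisfies that $\pi(g(z)) = \pi(g(z \res \gamma))$, and that $g$ fixes $z$ iff $g$ fixes $z \res \gamma$.

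\begin{definition}[Consistency]
Let $F$ be a finite set of permutations of $Z$, let $u \subseteq \theta$ be finite, and let $\vec a, \vec z \in Z^n$. We say that $\vec a$ is \emph{$(F,u)$-consistent with $\vec z$} if for all $g \in F$ and $i, j < n$:
\begin{enumerate}
\item for all $\nu \in u$, $\pi(g(a_i)) \in U_\nu$ iff $\pi(g(z_i)) \in U_\nu$;
\item if $g(a_i) = a_j$, then $g(z_i) = z_j$.
\end{enumerate}
The set of all such $\vec a$ is denoted by $N_{F,u}(\vec z)$.
\end{definition}

Only one implication is required in (2), and the case $i = j$ is included. Consistency is a reflexive and transitive relation, and it becomes stronger as $F$ and $u$ grow.

\begin{definition}
Let $G$ be a group of permutations of $Z$.
\begin{itemize}
\item A tuple $\vec z \in Z^n$ is a \emph{$G$-limit} of a set $A \subseteq Z^n$ if for all finite sets $F \subseteq G$, $u \subseteq \theta$, and $E \subseteq Z$, some member of $A \cap N_{F,u}(\vec z)$ avoids $E$.
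\item $G$ has the \emph{accumulation property} if for every $n < \omega$ and every sequence $\langle \vec z^{\,\alpha} : \alpha < \omega_1 \rangle$ of pairwise disjoint members of $Z^n$, there is some $\beta$ such that $\vec z^{\,\beta}$ is a $G$-limit of $\{ \vec z^{\,\alpha} : \alpha < \beta \}$.
\end{itemize}
\end{definition}

Being a $G$-limit of $A$ is absolute between models which contain $G$ and $A$. The empty tuple is a $G$-limit of its own singleton, so the case $n = 0$ of the accumulation property is trivial.

The next definition and lemma allow us to disregard the coordinates which a group does not move.

\begin{definition}
Let $\gamma \le \ka$. An indexed family $\{ \vec z^{\,\alpha} : \alpha \in I \}$ of pairwise disjoint members of $Z^n$ is \emph{$\gamma$-uniform} if there is a set $J \subseteq n$ such that:
\begin{enumerate}
\item for each $i \in n \setminus J$, $z^\alpha_i \res \gamma$ does not depend on $\alpha$;
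\item the tuples $\vec y^{\,\alpha} = (z^\alpha_i \res \gamma : i \in J)$, called the \emph{cores}, are pairwise disjoint;
\item for all $i, j < n$, whether $z^\alpha_i$ and $z^\alpha_j$ have the same $\gamma$-tail does not depend on $\alpha$.
\end{enumerate}
\end{definition}

Any $\omega_1$-sequence of pairwise disjoint $n$-tuples has an uncountable $\gamma$-uniform subsequence. Namely, thin out so that each map $\alpha \mapsto z^\alpha_i \res \gamma$ is constant or injective, and then use Lemma 2.1(3) and the pigeonhole principle.

\begin{lemma}[Cores]
Let $G$ be a group of $\gamma$-standard permutations, and let $\{ \vec z^{\,\alpha} : \alpha \in I \}$ be $\gamma$-uniform with cores $\vec y^{\,\alpha}$. Suppose that $\beta \in I$, $I_0 \subseteq I$ is infinite, and $\vec y^{\,\beta}$ is a $G$-limit of $\{ \vec y^{\,\alpha} : \alpha \in I_0 \}$. Then $\vec z^{\,\beta}$ is a $G$-limit of $\{ \vec z^{\,\alpha} : \alpha \in I_0 \}$.
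\end{lemma}

\begin{proof}
Let $J$ be as in Definition 3.5, and let finite sets $F$, $u$, and $E$ be given. Define
$$
E' = \{ g^m(z^\beta_i \res \gamma) : g \in F, \ m \in \{ -1, 1 \}, \ i \in n \setminus J \}.
$$
There are infinitely many $\alpha \in I_0$ such that $\vec y^{\,\alpha}$ is in $N_{F,u}(\vec y^{\,\beta})$ and avoids $E'$. This follows from the definition of a limit if $J$ is non-empty, and otherwise every $\alpha \in I_0$ has this property. Since the tuples $\vec z^{\,\alpha}$ are pairwise disjoint, we can fix such an $\alpha$ for which $\vec z^{\,\alpha}$ avoids $E$.

We check that $\vec z^{\,\alpha} \in N_{F,u}(\vec z^{\,\beta})$. Definition 3.3(1) holds because $\pi(g(z))$ depends only on $z \res \gamma$. For (2), assume that $g \in F$ and $g(z^\alpha_i) = z^\alpha_j$. Then $g(z^\alpha_i \res \gamma) = z^\alpha_j \res \gamma$. As $\vec y^{\,\alpha}$ avoids $E'$, either both of $i$ and $j$ are in $J$ or neither is. In each case, $g(z^\beta_i \res \gamma) = z^\beta_j \res \gamma$. Moreover, $z^\alpha_i$ and $z^\alpha_j$ have the same $\gamma$-tail, and therefore so do $z^\beta_i$ and $z^\beta_j$. It follows that $g(z^\beta_i) = z^\beta_j$.
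\end{proof}

\begin{lemma}
Let $G$ be a group of $\gamma$-standard permutations. If the accumulation property holds for sequences of tuples from $Z_\gamma$, then $G$ has the accumulation property.
\end{lemma}

\begin{proof}
It is enough to consider a $\gamma$-uniform sequence $\langle \vec z^{\,\alpha} : \alpha < \omega_1 \rangle$. Applying the hypothesis to the cores $\langle \vec y^{\,\alpha} : \omega \le \alpha < \omega_1 \rangle$, we get an infinite $\beta$ such that $\vec y^{\,\beta}$ is a $G$-limit of $\{ \vec y^{\,\alpha} : \alpha < \beta \}$. Now apply Lemma 3.6 with $I_0 = \beta$.
\end{proof}

\begin{lemma}
In $V$, the trivial group $\{ \id \}$ has the accumulation property.
\end{lemma}

\begin{proof}
If not, then by Lemma 3.7 there is a counterexample $\langle \vec x^{\,\alpha} : \alpha < \omega_1 \rangle$ consisting of tuples from $X$. Passing to a subsequence, assume that the set $\{ (i,j) : x^\alpha_i = x^\alpha_j \}$ does not depend on $\alpha$. For each $\beta$ there is a finite set $u_\beta \subseteq \theta$ such that no $\vec x^{\,\alpha}$ with $\alpha < \beta$ both avoids $u_\beta$ and belongs to $N_{\{ \id \},u_\beta}(\vec x^{\,\beta})$. This contradicts Proposition 2.3.
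\end{proof}

\section{Ranks and Blocks}

A homeomorphism from $X$ onto a subspace $Y$ has to preserve Cantor--Bendixson ranks. In this section we extend the rank function of $Y$ to all of $Z$, and use it to divide $Z_{\gamma+1}$ into countable pieces which a generic permutation can match up.

Throughout this section and the next, we work in a c.c.c.\ generic extension $W$ of $V$. Fix $\gamma < \ka$ and a group $G$ of $\gamma$-standard permutations which has the accumulation property in $W$.

Since consistency is reflexive and transitive, there is a topology $\sigma_G$ on $Z$ in which the sets $N_{F,u}(z)$, for finite $F \subseteq G$ and $u \subseteq \theta$, form a base of open neighborhoods of $z$. All topological notions in these two sections refer to $\sigma_G$.

\begin{lemma}
The following statements hold.
\begin{enumerate}
\item For all $z \in Z$, $z$ and $z \res \gamma$ belong to the same open sets.
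\item The subspace $X$ is Hausdorff and scattered.
\item Every point of $Z$ has a neighborhood containing fewer than $\theta$ points of $X$.
\item $Z$ is hereditarily separable.
\end{enumerate}
\end{lemma}

\begin{proof}
By the remarks after Definition 3.2, $N_{F,u}(z) = N_{F,u}(z \res \gamma)$, which gives (1). Each set $\pi^{-1}[U_\nu]$ is clopen, and $\nu \in U_\nu \subseteq \nu+1$. So if $x < y$ are in $X$ then $U_x$ separates them, and the least member of a non-empty subset of $X$ is isolated in that subset. This proves (2), and $\pi^{-1}[U_{\pi(z)}]$ witnesses (3) for $z$. For (4), in a non-separable subspace we can recursively choose points $z^\beta$ for $\beta < \omega_1$ such that $z^\beta$ is not in the closure of $\{ z^\alpha : \alpha < \beta \}$. These points are distinct, so they violate the accumulation property.
\end{proof}

For $Y \subseteq X$, let $Y^{(\alpha)}$ denote the $\alpha$-th Cantor--Bendixson derivative of the space $Y$, and let $L_\alpha(Y)$ be the set of isolated points of $Y^{(\alpha)}$. Thus $Y^{(\alpha)} = Y \setminus \bigcup_{\beta < \alpha} L_\beta(Y)$. Since $Y$ is scattered, each of its points belongs to exactly one $L_\alpha(Y)$.

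\begin{lemma}
Let $Y \subseteq X$ have size $\theta$.
\begin{enumerate}
\item If $O$ is open and $O \cap Y^{(\alpha)}$ is infinite, then $O \cap L_\alpha(Y)$ is infinite.
\item For all $\alpha < \theta$, $L_\alpha(Y)$ is countably infinite.
\item For all $z \in Z$, there are $\alpha < \theta$ and a neighborhood $O$ of $z$ such that $O \cap Y^{(\alpha)}$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The set $O \cap L_\alpha(Y)$ consists of the isolated points of the infinite scattered Hausdorff space $O \cap Y^{(\alpha)}$. So it is dense in that space, and hence is infinite.

(2) Each $L_\alpha(Y)$ is discrete and separable, and therefore countable. So for $\alpha < \theta$, $Y \setminus Y^{(\alpha)}$ has size less than $\theta$. Hence $Y^{(\alpha)}$ is infinite, and (1) applies with $O = Z$.

(3) Let $O$ be an open neighborhood of $z$ with $|O \cap X| < \theta$. Then $O$ is disjoint from $L_\alpha(Y)$ for some $\alpha < \theta$. By (1), $O \cap Y^{(\alpha)}$ is finite.
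\end{proof}

\begin{definition}
For $Y \subseteq X$ of size $\theta$ and $z \in Z$, let $\rk_Y(z)$ be the least $\alpha < \theta$ such that some neighborhood of $z$ has finite intersection with $Y^{(\alpha)}$.
\end{definition}

\begin{lemma}
Let $Y \subseteq X$ have size $\theta$. Then $\rk_Y(z) = \rk_Y(z \res \gamma)$ for all $z \in Z$, and $\rk_Y(y) = \alpha$ whenever $y \in L_\alpha(Y)$. In particular, $Y = \bigcup_{\alpha < \theta} L_\alpha(Y)$.
\end{lemma}

\begin{proof}
The first statement follows from Lemma 4.1(1). Let $y \in L_\alpha(Y)$. Then some neighborhood of $y$ meets $Y^{(\alpha)}$ only in $y$. If $\beta < \alpha$, then $y$ is a non-isolated point of the Hausdorff space $Y^{(\beta)}$, so every neighborhood of $y$ has infinite intersection with $Y^{(\beta)}$. By Lemma 4.2(3), $\alpha < \theta$ and $\rk_Y(y) = \alpha$.
\end{proof}

\begin{proposition}[Blocks]
Let $Y \subseteq X$ have size $\theta$. Then there is a partition $\{ B^Y_{\alpha,\iota} : \alpha < \theta, \ \iota < \ka \}$ of $Z_{\gamma+1}$ into countably infinite sets, called \emph{blocks}, such that for all $\alpha < \theta$ and $\iota < \ka$:
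\begin{enumerate}
\item $B^Y_{\alpha,0} = L_\alpha(Y)$;
\item $\rk_Y(b) = \alpha$ for all $b \in B^Y_{\alpha,\iota}$;
\item if $z \in Z$, and either $\alpha < \rk_Y(z)$, or $\alpha = \rk_Y(z)$ and $\iota > 0$, then every neighborhood of $z$ has infinite intersection with $B^Y_{\alpha,\iota}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $d \in Z_\gamma$ and $\zeta < \ka$, let $d[\zeta]$ be the member of $Z_{\gamma+1}$ obtained from $d$ by changing its value at coordinate $\gamma$ to $\zeta$. Partition $\ka \setminus \{ 0 \}$ into countably infinite sets $K_\iota$ for $0 < \iota < \ka$.

Fix $\alpha < \theta$, and let $C = \{ z \in Z_\gamma : \rk_Y(z) = \alpha \}$. This set contains $L_\alpha(Y)$, and by Lemma 4.1(4) it has a countable dense subset $D$. The sets
$$
\{ d[\zeta] : d \in D, \ \zeta \in K_\iota \} \qquad (0 < \iota < \ka)
$$
are countably infinite, pairwise disjoint, and disjoint from $X$. By Lemma 4.4 their members have rank $\alpha$. At most $\ka$-many points of $Z_{\gamma+1} \setminus Y$ with rank $\alpha$ lie outside all of these sets. Distribute those points among the sets, at most one to each, and call the resulting sets $B^Y_{\alpha,\iota}$. Let $B^Y_{\alpha,0} = L_\alpha(Y)$. Doing this for every $\alpha$ gives a partition satisfying (1) and (2).

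For (3), let $O$ be an open neighborhood of $z$. If $\alpha < \rk_Y(z)$, then $O \cap L_\alpha(Y)$ is infinite by Lemma 4.2(1). This settles the case $\iota = 0$ and shows that $O$ meets $C$. If $\alpha = \rk_Y(z)$, then $z \res \gamma \in O \cap C$. So in both cases $O$ contains some $d \in D$. By Lemma 4.1(1), $O$ contains $d[\zeta]$ for every $\zeta$, which settles the case $\iota > 0$.
\end{proof}

\section{Separation and the Key Property}

We now add one permutation which maps $X$ onto a given subspace, and prove that limits survive when this permutation is adjoined to the group. Let $W$, $\gamma$, and $G$ be as in the previous section. In $W$, fix a set $Y \subseteq X$ of size $\theta$, and fix partitions into blocks for both $X$ and $Y$. Ranks and derivatives are always those computed in $W$ from $\sigma_G$.

\begin{definition}
Let $\q$ be the set of all finite injective functions
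$$
q \subseteq \bigcup \{ B^X_{\alpha,\iota} \times B^Y_{\alpha,\iota} : \alpha < \theta, \ \iota < \ka \},
$$
ordered by reverse inclusion.
\end{definition}

Let $\cc$ be the finite support product, indexed by $\theta \times \ka$, of copies of the poset of finite partial injections from $\omega$ to $\omega$. Enumerating each block in order type $\omega$ gives an isomorphism between $\cc$ and $\q$. The factors of $\cc$ are countable and atomless, so $\cc$ and $\q$ are c.c.c.\ and forcing equivalent to $\add(\omega,\ka)$.

Let $K$ be a $W$-generic filter on $\q$. Since the blocks are infinite, $\bigcup K$ is a permutation of $Z_{\gamma+1}$ which maps each $B^X_{\alpha,\iota}$ onto $B^Y_{\alpha,\iota}$. Let $f$ be its $(\gamma+1)$-standard extension, which we call the \emph{generic permutation}. A condition is in $K$ iff it is a subset of $f$. Let $G^+$ be the group generated by $G \cup \{ f \}$. For the rest of the section we work in $W[K]$.

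\begin{lemma}
$f[X] = Y$, and $\rk_Y(f(z)) = \rk_X(z)$ for all $z \in Z$.
\end{lemma}

\begin{proof}
The first statement follows from Proposition 4.5(1) and Lemma 4.4. The second holds on $Z_{\gamma+1}$ by Proposition 4.5(2). It then holds on $Z$ by Lemma 4.4, since $f(z) \res (\gamma+1) = f(z \res (\gamma+1))$.
\end{proof}

The following notion resembles separation (compare \cite[Definition 4.3]{KM}).

\begin{definition}[Separation]
Let $n \le m < \omega$. A \emph{separated diagram from $n$ to $m$} is a sequence $\langle (j_k,h_k) : n \le k < m \rangle$ such that $j_k < k$ and $h_k \in G \cup \{ f, f^{-1} \}$ for each $k$. A tuple $\vec a \in Z^m$ \emph{satisfies} the diagram if $a_k = h_k(a_{j_k})$ whenever $n \le k < m$.
\end{definition}

So after the first $n$ entries, the diagram prescribes exactly one relation between each entry and the earlier ones. Because tuples may have repetitions, any finite set of words can be put into this form.

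\begin{lemma}[Unfolding]
Let $F \subseteq G^+$ be finite and let $n < \omega$. Then there are a separated diagram from $n$ to some $m$, and indices $k(g,i) < m$ for $g \in F$ and $i < n$, such that $a_{k(g,i)} = g(a_i)$ for every tuple $\vec a$ which satisfies the diagram.
\end{lemma}

\begin{proof}
Handle the pairs $(g,i)$ one after another. Write $g = h^{(l)} \circ \cdots \circ h^{(1)}$ with each factor in $G \cup \{ f, f^{-1} \}$, and append $l$ new entries. The first is prescribed to be the image of entry $i$ under $h^{(1)}$, and each later one to be the image of the preceding entry under the next factor. Let $k(g,i)$ be the index of the last of these entries.
\end{proof}

For $R \subseteq n \times n$ and $\vec a \in Z^n$, write $R(\vec a) = \{ (a_i,a_j) : (i,j) \in R \}$.

\begin{definition}
An \emph{approximation of length $n$} is a triple $(\vec z,R,A)$ such that:
\begin{enumerate}
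\item $\vec z \in Z^n$, $R \subseteq n \times n$, and $R(\vec z) \subseteq f$;
\item $A \in W$, $A \subseteq (Z_{\gamma+1})^n$, and $R(\vec a) \in \q$ for all $\vec a \in A$;
\item $\vec z$ is a $G$-limit of $A$.
\end{enumerate}
An approximation $(\vec z^{\,\prime},R',A')$ \emph{extends} $(\vec z,R,A)$ if $\vec z$ is an initial segment of $\vec z^{\,\prime}$, $R \subseteq R'$, and every member of $A'$ has an initial segment in $A$.
\end{definition}

The entries of $\vec z$ are not required to lie in $Z_{\gamma+1}$. This is important at limit stages of the forcing.

\begin{lemma}[One-Step Lifting]
Let $(\vec z,R,A)$ be an approximation of length $n$, let $j < n$, and let $h \in G \cup \{ f, f^{-1} \}$. Let $y = h(z_j)$. Then there is an approximation $(\vec z^{\,\frown} y,R',A')$ extending $(\vec z,R,A)$ such that for all $\vec a \in A'$, if $R'(\vec a) \subseteq f$ then $a_n = h(a_j)$.
\end{lemma}

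\begin{proof}
In each case below, all of the requirements are immediate from the definitions of $R'$ and $A'$, except that $\vec z^{\,\frown} y$ is a $G$-limit of $A'$. To verify this, we consider finite sets $F \subseteq G$, $u \subseteq \theta$, and $E \subseteq Z$, where without loss of generality $\id \in F$.

Case 1: $h \in G$. Let $R' = R$ and $A' = \{ \vec a^{\,\frown} h(a_j) : \vec a \in A \}$. Given $F$, $u$, and $E$, let
$$
F' = \{ h^{-k} \circ g \circ h^l : g \in F, \ k, l \in \{ 0, 1 \} \}.
$$
Choose $\vec a \in A \cap N_{F',u}(\vec z)$ which avoids $E \cup h^{-1}[E]$. Each instance of Definition 3.3 for the longer tuples and $F$ is an instance for $\vec a$, $\vec z$, and $F'$. So $\vec a^{\,\frown} h(a_j)$ is in $N_{F,u}(\vec z^{\,\frown} y)$, and it avoids $E$.

Case 2: $h = f$. Let $R' = R \cup \{ (j,n) \}$ and
$$
A' = \{ \vec a^{\,\frown} b : \vec a \in A, \ R(\vec a) \cup \{ (a_j,b) \} \in \q \}.
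$$
Note that $A' \in W$. Let $\delta = \rk_X(z_j)$, which is equal to $\rk_Y(y)$ by Lemma 5.2. Given $F$, $u$, and $E$, we may enlarge them so that
$$
N_{F,u}(z_j) \cap X^{(\delta)} \subseteq E.
$$
Choose $\vec a \in A \cap N_{F,u}(\vec z)$ which avoids $E$. We find $b \notin E$ such that $\vec a^{\,\frown} b$ is in $A' \cap N_{F,u}(\vec z^{\,\frown} y)$.

First, suppose that $a_j$ is in the domain of $R(\vec a)$. Fix $(k,l) \in R$ with $a_j = a_k$. Since $\id \in F$, consistency gives $z_j = z_k$, and hence $y = f(z_k) = z_l$. Let $b = a_l$. Then $(a_j,b)$ is already in $R(\vec a)$, and the tuples $\vec a^{\,\frown} b$ and $\vec z^{\,\frown} y$ are obtained from $\vec a$ and $\vec z$ by repeating entry $l$. So $b$ is as required.

Secondly, suppose that $a_j$ is not in the domain of $R(\vec a)$. Fix $\alpha$ and $\iota$ such that $a_j \in B^X_{\alpha,\iota}$. The set $N_{F,u}(z_j)$ is an open neighborhood of $a_j$ which has finite intersection with $X^{(\delta)}$, so $\alpha = \rk_X(a_j) \le \delta$. Since $a_j \notin E$, we also have that $a_j \notin X^{(\delta)}$. So if $\alpha = \delta$, then $\iota > 0$. By Proposition 4.5(3) for $Y$, the set $N_{F,u}(y) \cap B^Y_{\alpha,\iota}$ is infinite. Choose a member $b$ of it which is not in the finite set
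$$
E \cup \{ g^m(a_i) : g \in F, \ m \in \{ -1, 1 \}, \ i < n \}.
$$
In particular, $b$ is not an entry of $\vec a$, so $R(\vec a) \cup \{ (a_j,b) \} \in \q$. For $g \in F$ and $i < n$, neither $g(a_i) = b$ nor $g(b) = a_i$ holds. The other instances of Definition 3.3 involve only $\vec a$ or only $b$, and they hold because $\vec a \in N_{F,u}(\vec z)$ and $b \in N_{F,u}(y)$.

Case 3: $h = f^{-1}$. Let $R' = R \cup \{ (n,j) \}$ and
$$
A' = \{ \vec a^{\,\frown} b : \vec a \in A, \ R(\vec a) \cup \{ (b,a_j) \} \in \q \}.
$$
By Lemma 5.2, $\rk_Y(z_j) = \rk_X(y)$. The argument of Case 2 applies after exchanging $X$ with $Y$ and replacing $f$, $R$, and all conditions by their inverses.
\end{proof}

\begin{proposition}[Key Property]
Let $(\vec z,R,A)$ be an approximation. Then $\vec z$ is a $G^+$-limit of $\{ \vec a \in A : R(\vec a) \subseteq f \}$.
\end{proposition}

\begin{proof}
Let $n$ be the length of the approximation, and let $F \subseteq G^+$, $u \subseteq \theta$, and $E \subseteq Z$ be finite. Fix a separated diagram from $n$ to $m$ and indices $k(g,i)$ as in Lemma 5.4. Apply Lemma 5.6 once for each term of the diagram. We obtain an approximation $(\vec z^{\,*},R^*,A^*)$ of length $m$ extending $(\vec z,R,A)$ such that $\vec z^{\,*}$ satisfies the diagram, and so does every $\vec a \in A^*$ with $R^*(\vec a) \subseteq f$.

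Let $D$ be the set of $q \in \q$ such that $R^*(\vec a) \subseteq q$ for some $\vec a \in A^* \cap N_{\{ \id \},u}(\vec z^{\,*})$ which avoids $E$. All of the parameters in this definition belong to $W$, so $D \in W$. To see that $D$ is dense, let $q \in \q$. Since $\vec z^{\,*}$ is a $G$-limit of $A^*$, some $\vec a \in A^* \cap N_{\{ \id \},u}(\vec z^{\,*})$ avoids $E$ as well as the domain and range of $q$. Then $q \cup R^*(\vec a)$ is a condition in $D$.

By genericity, fix $\vec a \in A^* \cap N_{\{ \id \},u}(\vec z^{\,*})$ which avoids $E$ and satisfies $R^*(\vec a) \subseteq f$. Let $\vec b = (a_0,\ldots,a_{n-1})$. Then $\vec b \in A$, $R(\vec b) \subseteq f$, and $\vec b$ avoids $E$. For $g \in F$ and $i < n$,
$$
g(a_i) = a_{k(g,i)} \quad \text{and} \quad g(z_i) = z^*_{k(g,i)}.
$$
So for $\nu \in u$, $\pi(g(a_i)) \in U_\nu$ iff $\pi(g(z_i)) \in U_\nu$. And if $j < n$ and $g(a_i) = a_j$, then $a_{k(g,i)} = a_j$, so $z^*_{k(g,i)} = z_j$, that is, $g(z_i) = z_j$. Hence $\vec b \in N_{F,u}(\vec z)$.
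\end{proof}

\section{The Forcing Poset}

We now repeat the construction of the previous section $\ka$-many times. Since every poset $\q$ is isomorphic to the ground model poset $\cc$, this can be done with a product.

\begin{definition}
For $\gamma \le \lambda \le \ka$, let $\p_{\gamma,\lambda}$ be the finite support product of copies of $\cc$ indexed by $\lambda \setminus \gamma$. Let $\p_\lambda = \p_{0,\lambda}$ and $\p = \p_\ka$.
\end{definition}

These posets are c.c.c., and $\p$ has size $\ka$ and is forcing equivalent to $\add(\omega,\ka)$. For a generic filter $H$, write $H_\gamma$ for its restriction to $\p_\gamma$ and $H(\gamma)$ for its projection to coordinate $\gamma$, and let $W_\gamma = V[H_\gamma]$.

There are $\ka^\theta = \ka$ nice $\p$-names for subsets of $X$. Since $\mathrm{cf}(\ka) > \theta$, each of them is a $\p_\gamma$-name for some $\gamma < \ka$. Listing each such name $\ka$-many times, we obtain a sequence $\langle \dot Y_\gamma : \gamma < \ka \rangle$ such that $\dot Y_\gamma$ is a $\p_\gamma$-name for a subset of $X$ of size $\theta$, and $\p$ forces that every subset of $X$ of size $\theta$ is equal to some $\dot Y_\gamma$. (If the $\gamma$-th name on the list is not a $\p_\gamma$-name, or if its value has size less than $\theta$, then the value of $\dot Y_\gamma$ is $X$.)

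\begin{definition}
By recursion on $\gamma < \ka$, define $\p_{\gamma+1}$-names for $(\gamma+1)$-standard permutations $f_\gamma$ as follows. Let $G_\gamma \in W_\gamma$ be the group generated by $\{ f_\xi : \xi < \gamma \}$. Say that $\gamma$ is \emph{active} if $G_\gamma$ has the accumulation property in $W_\gamma$.

Fix $\p_\gamma$-names for objects $\q_\gamma$ and $e_\gamma$ such that the following is forced: if $\gamma$ is active, then $\q_\gamma$ is the poset of Definition 5.1 for $\gamma$, $G_\gamma$, $Y_\gamma$, and some choice of blocks, and $e_\gamma : \cc \to \q_\gamma$ is an isomorphism. If $\gamma$ is active, let $f_\gamma$ be the generic permutation given by the filter $e_\gamma[H(\gamma)]$. Otherwise, let $f_\gamma = \id$.
\end{definition}

We define $G_\ka$, and what it means for $\ka$ to be active, in the same way. Each $G_\gamma$ consists of $\gamma$-standard permutations. So at an active stage $\gamma < \ka$, the results of Section 5 apply with $W = W_\gamma$, $W[K] = W_{\gamma+1}$, and $G^+ = G_{\gamma+1}$. In the next section we show that every stage is active.

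\begin{lemma}[Persistence]
Let $\gamma \le \lambda \le \ka$, and assume that every $\xi < \lambda$ is active. Suppose that $A \in W_\gamma$, $A \subseteq (Z_\gamma)^n$, and $\vec z \in Z^n$ is a $G_\gamma$-limit of $A$. Then $\vec z$ is a $G_\lambda$-limit of $A$.
\end{lemma}

\begin{proof}
We show by induction on $\eta$ with $\gamma \le \eta \le \lambda$ that $\vec z$ is a $G_\eta$-limit of $A$. To pass from $\eta$ to $\eta+1$, apply Proposition 5.7 to the approximation $(\vec z,\emptyset,A)$. If $\eta > \gamma$ is a limit ordinal, then every finite subset of $G_\eta$ is contained in $G_\xi$ for some $\xi$ with $\gamma \le \xi < \eta$.
\end{proof}

\begin{definition}
In $V[H]$, let $\tau$ be the topology on $Z$ generated by the sets
$$
\{ z \in Z : \pi(g(z)) \in U_\nu \} \qquad (g \in G_\ka, \ \nu < \theta)
$$
and their complements. The \emph{generic space} is the set $X$ with the topology inherited from $\tau$.
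\end{definition}

\begin{proposition}
The generic space is zero-dimensional and Hausdorff. If every $\gamma < \ka$ is active, then it is a Toronto space.
\end{proposition}

\begin{proof}
The topology $\tau$ is generated by clopen sets, and the sets $U_\nu$ separate the points of $X$. Each member of $G_\ka$ permutes the generating sets, and so is a homeomorphism of $(Z,\tau)$. Let $Y \subseteq X$ have size $\theta$, and fix $\gamma < \ka$ with $Y = Y_\gamma$. If $\gamma$ is active, then $f_\gamma[X] = Y$ by Lemma 5.2. So the restriction of $f_\gamma$ to $X$ is a homeomorphism from $X$ onto its subspace $Y$.
\end{proof}

\section{The Generic Space is Hereditarily Separable}

It remains to prove that the accumulation property holds at every stage. We begin with the successor step, which corresponds to the amalgamation of isomorphic conditions in \cite[Theorem 7.1]{KM}.

\begin{proposition}
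In the setting of Section 5, $\q$ forces over $W$ that $G^+$ has the accumulation property.
\end{proposition}

\begin{proof}
Suppose not. By Lemma 3.7, some $q \in \q$ forces that a name $\dot s$ denotes a counterexample consisting of $n$-tuples from $Z_{\gamma+1}$, where $n > 0$. Working in $W$, for each $\alpha < \omega_1$ choose $q_\alpha \le q$ deciding $\dot s(\alpha)$ to be $\vec z^{\,\alpha}$. Pass to an uncountable set $I$ of indices on which the conditions $q_\alpha$, as sets of ordered pairs, form a $\Delta$-system with root $r$, and the sets $q_\alpha \setminus r$ have the same size $m$. For $\alpha \in I$, write $q_\alpha \setminus r = \{ (c^\alpha_l,d^\alpha_l) : l < m \}$, and define
$$
\vec v^{\,\alpha} = (z^\alpha_0,\ldots,z^\alpha_{n-1},c^\alpha_0,\ldots,c^\alpha_{m-1},d^\alpha_0,\ldots,d^\alpha_{m-1}).
$$
Letting $R = \{ (n+l,n+m+l) : l < m \}$, we have that $q_\alpha = r \cup R(\vec v^{\,\alpha})$.

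Each point is an entry of $\vec v^{\,\alpha}$ for only countably many $\alpha \in I$. For the first $n$ entries this is Lemma 2.1(2). For the others, a given point occurs in only countably many of the pairs allowed by Definition 5.1, since blocks are countable, and each pair belongs to $q_\alpha \setminus r$ for at most one $\alpha \in I$. By Lemma 2.1(3), we may assume that the tuples $\vec v^{\,\alpha}$ for $\alpha \in I$ are pairwise disjoint.

Since $G$ has the accumulation property in $W$, there is $\beta \in I$ such that $\vec v^{\,\beta}$ is a $G$-limit of $A = \{ \vec v^{\,\alpha} : \alpha \in I \cap \beta \}$. Let $K$ be a generic filter containing $q_\beta$. Then $(\vec v^{\,\beta},R,A)$ is an approximation. As $r \subseteq f$, for $\alpha \in I$ we have that $R(\vec v^{\,\alpha}) \subseteq f$ iff $q_\alpha \in K$. So by Proposition 5.7 (Key Property), $\vec v^{\,\beta}$ is a $G^+$-limit of
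$$
\{ \vec v^{\,\alpha} : \alpha \in I \cap \beta, \ q_\alpha \in K \}.
$$
Restricting to the first $n$ entries, the $\beta$-th term of the sequence named by $\dot s$ is a $G^+$-limit of the earlier terms. This contradicts that $q \in K$.
\end{proof}

\begin{thm}
For all $\lambda \le \ka$, $\p_\lambda$ forces that $G_\lambda$ has the accumulation property.
\end{thm}

\begin{proof}
The proof is by induction on $\lambda$. The case $\lambda = 0$ is Lemma 3.8, and the successor case is Proposition 7.1. Let $\lambda$ be a limit ordinal such that every $\xi < \lambda$ is forced to be active, and suppose that the statement fails for $\lambda$. By Lemma 3.7, some $p \in \p_\lambda$ forces that a name $\dot s$ denotes a counterexample consisting of $n$-tuples from $Z_\lambda$.

For each $\alpha < \omega_1$, choose $p_\alpha \le p$ deciding $\dot s(\alpha)$ to be $\vec z^{\,\alpha}$. Let $s_\alpha$ be the union of the support of $p_\alpha$ and the supports of the entries of $\vec z^{\,\alpha}$. This is a finite subset of $\lambda$.

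\medskip

\underline{Claim 1:} There are $\gamma < \lambda$ and an uncountable set $I \subseteq \omega_1$ such that, letting $t_\alpha = s_\alpha \setminus \gamma$:
\begin{enumerate}
\item[(a)] the sets $t_\alpha$ for $\alpha \in I$ have the same size;
\item[(b)] for $\alpha < \beta$ in $I$, every member of $t_\alpha$ is less than every member of $t_\beta$;
\item[(c)] the family $\{ \vec z^{\,\alpha} : \alpha \in I \}$ is $\gamma$-uniform.
\end{enumerate}

\emph{Proof.} First thin out so that the sets $s_\alpha$ have the same size. Let $l$ be the largest number such that for some $\gamma < \lambda$, $|s_\alpha \cap \gamma| \ge l$ for uncountably many of the remaining $\alpha$. Fix such a $\gamma$, and keep the uncountably many $\alpha$ for which $|s_\alpha \cap \gamma| = l$. This gives (a). By the maximality of $l$, for each $\xi < \lambda$ only countably many of the remaining $\alpha$ satisfy $t_\alpha \cap (\xi+1) \ne \emptyset$. So we can recursively choose an uncountable set of indices satisfying (b). Finally, thin out to get (c) using Lemma 2.1(2,3) and the remark after Definition 3.5. \qedsymbol

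\medskip

Let $\vec y^{\,\alpha}$ for $\alpha \in I$ be the cores. By Lemma 2.1(1), fix a generic filter $H_\gamma$ on $\p_\gamma$ such that
$$
I' = \{ \alpha \in I : p_\alpha \res \gamma \in H_\gamma \}
$$
is uncountable. We now work in $W_\gamma$, where $G_\gamma$ has the accumulation property.

\medskip

\underline{Claim 2:} There are a countable limit ordinal $\delta$ and $\beta \in I' \setminus \delta$ such that $I_0 = I' \cap \delta$ is unbounded in $\delta$, and for all $\epsilon < \delta$, $\vec y^{\,\beta}$ is a $G_\gamma$-limit of $\{ \vec y^{\,\alpha} : \alpha \in I_0 \setminus \epsilon \}$.

\emph{Proof.} For each $\epsilon < \omega_1$ there is a countable ordinal $h(\epsilon) > \epsilon$ such that for all $\beta \in I' \setminus h(\epsilon)$, $\vec y^{\,\beta}$ is a $G_\gamma$-limit of
$$
\{ \vec y^{\,\alpha} : \alpha \in I', \ \epsilon \le \alpha < h(\epsilon) \}.
$$
Otherwise, we could recursively choose an increasing $\omega_1$-sequence from $I' \setminus \epsilon$ along which no core is a $G_\gamma$-limit of the earlier ones, contrary to the accumulation property. In particular, the displayed set is non-empty. Let $\delta$ be a countable limit ordinal closed under $h$, and let $\beta$ be any member of $I' \setminus \delta$. \qedsymbol

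\medskip

Let $\mu$ be the least ordinal $\ge \gamma$ such that $t_\alpha \subseteq \mu$ for all $\alpha \in I_0$. By (a) and (b), $\mu < \lambda$ and $t_\beta \cap \mu = \emptyset$. For $\alpha \in I_0$, we can regard $p_\alpha$ as a condition in $\p_\mu$, and $\vec z^{\,\alpha}$ is a tuple from $Z_\mu$.

\medskip

\underline{Claim 3:} The poset $\p_{\gamma,\mu}$ forces over $W_\gamma$ that $\vec z^{\,\beta}$ is a $G_\mu$-limit of
$$
A = \{ \vec z^{\,\alpha} : \alpha \in I_0, \ p_\alpha \in H_\mu \}.
$$

\emph{Proof.} If the sets $t_\alpha$ are empty, then $\mu = \gamma$ and $p_\alpha \in H_\mu$ for all $\alpha \in I_0$. The claim then follows from Claim 2 and Lemma 3.6 (Cores). So assume that they are non-empty. Since $I_0$ has no largest element, (b) implies that $\mu$ is a limit ordinal greater than $\gamma$.

Let $q \in \p_{\gamma,\mu}$, let $u \subseteq \theta$ and $E \subseteq Z$ be finite, and let $F$ be a finite set of group words in the letters $f_\xi$ for $\xi < \mu$. We also write $F$ for the set of permutations which these words denote. It suffices to find $\alpha \in I_0$ such that $\vec z^{\,\alpha}$ avoids $E$ and some extension of $q$ forces that $\vec z^{\,\alpha} \in A \cap N_{F,u}(\vec z^{\,\beta})$.

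Fix $\eta$ with $\gamma \le \eta < \mu$ such that $q \in \p_{\gamma,\eta}$ and the words in $F$ involve only letters $f_\xi$ with $\xi < \eta$. By (b), fix $\epsilon < \delta$ such that $t_\alpha \cap \eta = \emptyset$ for all $\alpha$ in the infinite set $I_1 = I_0 \setminus \epsilon$. Pass to a generic extension $W_\eta$ of $W_\gamma$ by a filter containing $q$. By Claim 2 and Lemma 6.3 (Persistence), $\vec y^{\,\beta}$ is a $G_\eta$-limit of $\{ \vec y^{\,\alpha} : \alpha \in I_1 \}$.

For $\alpha \in I_1 \cup \{ \beta \}$, the supports of the entries of $\vec z^{\,\alpha}$ are disjoint from $\eta \setminus \gamma$. So $z^\alpha_i \res \eta = z^\alpha_i \res \gamma$ for all $i < n$, and two entries have the same $\eta$-tail iff they have the same $\gamma$-tail. Hence the family $\{ \vec z^{\,\alpha} : \alpha \in I_1 \cup \{ \beta \} \}$ is $\eta$-uniform, with the same cores as before. By Lemma 3.6 applied to $G_\eta$, there is $\alpha \in I_1$ such that $\vec z^{\,\alpha}$ avoids $E$ and belongs to $N_{F,u}(\vec z^{\,\beta})$.

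Fix $q' \le q$ in $\p_{\gamma,\eta}$ which forces this over $W_\gamma$. The part of $p_\alpha$ from $\gamma$ on has its support contained in $\mu \setminus \eta$, so it can be combined with $q'$ into a condition of $\p_{\gamma,\mu}$. Since $p_\alpha \res \gamma \in H_\gamma$, this condition also forces that $\vec z^{\,\alpha} \in A$. \qedsymbol

\medskip

As $p_\beta \res \gamma \in H_\gamma$, we can extend $H_\gamma$ to a generic filter $H_\lambda$ on $\p_\lambda$ which contains $p_\beta$, and hence $p$. The set $A$ of Claim 3 belongs to $W_\mu$ and consists of tuples from $Z_\mu$. By Claim 3 and Lemma 6.3, $\vec z^{\,\beta}$ is a $G_\lambda$-limit of $A$. But $\vec z^{\,\beta}$ is the $\beta$-th term of the sequence named by $\dot s$, and every member of $A$ is an earlier term. This contradicts the choice of $p$.
\end{proof}

\begin{corollary}
The poset $\p$ forces that the generic space is a Toronto space all of whose finite powers are hereditarily separable.
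\end{corollary}

\begin{proof}
It is a Toronto space by Proposition 6.5 and Theorem 7.2. Suppose that $X^n$ has a non-separable subspace in $V[H]$. Then there is a sequence $\langle \vec x^{\,\alpha} : \alpha < \omega_1 \rangle$ in $X^n$ no term of which is in the closure of the earlier terms. Passing to a subsequence, assume that each coordinate is constant or injective as a function of $\alpha$, and that the tuples $\vec y^{\,\alpha}$ formed from the non-constant coordinates are pairwise disjoint.

By Theorem 7.2 for $\lambda = \ka$, some $\vec y^{\,\beta}$ is a $G_\ka$-limit of $\{ \vec y^{\,\alpha} : \alpha < \beta \}$. Every neighborhood of $\vec y^{\,\beta}$ in the appropriate power of $(Z,\tau)$ contains a set of the form $N_{F,u}(\vec y^{\,\beta})$ with $F \subseteq G_\ka$. So $\vec y^{\,\beta}$ is in the closure of $\{ \vec y^{\,\alpha} : \alpha < \beta \}$. Since the other coordinates are constant, $\vec x^{\,\beta}$ is in the closure of $\{ \vec x^{\,\alpha} : \alpha < \beta \}$, which is a contradiction.
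\end{proof}

Recall that $V$ was obtained by forcing with $\bb$. The definition of $\p$ is absolute, so the entire extension is by $\bb \times \p$, which is forcing equivalent to $\add(\omega,\ka)$. An uncountable separable space is not discrete. So the main theorem follows from Proposition 6.5 and Corollary 7.3.

\medskip

For the remaining statements, $\theta$, $\ka$, and $X$ are no longer fixed. The next lemma is the known counting argument mentioned in the introduction (see \cite{steprans} and \cite{brian}).

\begin{lemma}
Let $X$ be a Hausdorff Toronto space of uncountable size $\theta$ with only countably many isolated points. If $\theta = \omega_1$ or $X$ is regular, then $2^\theta = 2^\omega$.
\end{lemma}

\begin{proof}
Of two disjoint non-empty open sets, at least one has a complement of size $\theta$. Adding a point of that open set to its complement gives a subspace of size $\theta$ with an isolated point. So every subspace of size $\theta$ has a non-empty countable set of isolated points. By induction, for all $\alpha < \theta$, $X^{(\alpha)}$ has size $\theta$ and $L_\alpha(X)$ is non-empty and countable. The union of these levels is a scattered subspace of size $\theta$. Hence $X$ is scattered, and its isolated points form a countable dense set.

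A continuous map from $X$ to $X$ is determined by its values on this dense set, and every subset of size $\theta$ is the range of such a map. So $2^\theta \le \theta^\omega$, and it is enough to show that $\theta \le 2^\omega$. This is clear if $\theta = \omega_1$. If $X$ is regular, then its regular open sets form a base, which has size at most $2^\omega$ by separability. Assigning to each $x \in L_\alpha(X)$ a basic set which meets $X^{(\alpha)}$ exactly in $x$ gives an injection of $X$ into this base.
\end{proof}

\begin{corollary}
If \textsf{ZFC} is consistent, then the statement that every Hausdorff Toronto space of size $\omega_1$ is discrete is independent of \textsf{ZFC}.
\end{corollary}

\begin{proof}
A non-discrete Toronto space of size $\omega_1$ has only countably many isolated points, so by Lemma 7.4 the statement follows from \textsf{CH}. By the main theorem, it fails after adding $2^{\omega_1}$-many Cohen reals.
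\end{proof}

\begin{corollary}
Let $\ka$ be an infinite cardinal with $\ka^\omega = \ka$. Then $\add(\omega,\ka)$ forces that for every uncountable cardinal $\theta$, there is a separable regular Toronto space of size $\theta$ if and only if $2^\theta = 2^\omega$.
\end{corollary}

\begin{proof}
The forward implication follows from Lemma 7.4. In the extension, $2^\omega = \ka$. If also $2^\theta = \ka$, then $\ka^\theta = \ka$ holds there, and therefore holds in the ground model. So the main theorem applies.
\end{proof}

\bigskip

For $\theta = \omega_1$, the generic space is uncountable and locally countable, so it is not Lindel\"{o}f and is therefore a strong S-space. Kunen \cite{kunenMA} proved that there are no strong S-spaces under $\textsf{MA}_{\omega_1}$. Our method thus leaves the following open.

\begin{question}
Is $\textsf{MA}_{\omega_1}$ consistent with the existence of a non-discrete Hausdorff Toronto space of size $\omega_1$?
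\end{question}

\end{document}
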